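# Resonances and an Eyring–Kramers law for random Poincaré maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random Poincaré map of an ordinary differential equation with $N$ stable periodic orbits and hyperbolic limit sets, perturbed by white noise of small intensity $\sigma$. The dimension is arbitrary, and nothing is assumed about the invariant measure. We show that the whole nonzero spectrum converges to an explicit set of products of Floquet multipliers. In particular the spectral gap, previously bounded below by $c/\log(\sigma^{-1})$, has an explicit positive limit. We then express the leading eigenvalues through transition rates, without a metastable hierarchy. Finally we compute these rates, prefactor included, whenever each optimal path crosses a single saddle of index one. For non-degenerate optimal paths this gives $1-\lambda_k\sim\alpha_k\,\sigma\,e^{-\Delta_k/\sigma^2}$ with explicit constants. The formula for the rates also covers transitions between stable equilibria of non-Gibbsian diffusions.

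*2020 Mathematics Subject Classification.* 60J60, 60J35, 60F10, 37C30.

## 1 Introduction

Poincaré maps turn periodic orbits of a differential equation into fixed points. When noise of intensity $\sigma$ is added, the successive returns to a section form a Markov chain, called a random Poincaré map. If there are $N\ge2$ stable periodic orbits, this chain relaxes quickly near each of them and moves between them only rarely. Both phenomena are encoded in the eigenvalues $\lambda_0,\lambda_1,\dots$ of its kernel $K$.

Baudel and Berglund [1, Theorem 3.2] studied these eigenvalues when the stable orbits form a metastable hierarchy. They showed that exactly $N$ of them are exponentially close to $1$, expressed these through committor functions, and proved that
$$|\lambda_k|\le 1-\frac{c}{\log(\sigma^{-1})}\qquad(k\ge N).\tag{1.1}$$
Berglund [2] obtained the same count and gap without the hierarchy, together with an approximation by an $N$-state chain. Both papers evaluate the transition probabilities only up to logarithmic equivalence, and both leave sharp asymptotics open.

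For reversible diffusions, sharp asymptotics are given by the Eyring–Kramers law [6]. It has been extended to non-reversible diffusions whose invariant measure is a known Gibbs measure [4, 14, 15, 17]. Beyond this class, prefactors have been derived formally for stable equilibria [5, 19], periodically driven systems [16] and noisy maps [9]. Le Peutrec, Michel and Nectoux [18] proved a non-Gibbsian formula for the exit through a non-characteristic boundary. They left open the exit through a saddle, near which the invariant density is hard to control. In the plane, Berglund and Gentz [3] described where an unstable periodic orbit is crossed.

This work contains three results.

* Theorem 3.1 gives the limit of the whole nonzero spectrum of $K$. It replaces (1.1) by $|\lambda_N|\to\rho_\star$, with $\rho_\star<1$ explicit.
* Theorem 3.2 gives each $1-\lambda_k$, $1\le k\le N-1$, up to a factor $1+o(1)$, in terms of the transition rates of the diffusion. No hierarchy is needed.
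* Theorem 3.4, our main result, is an Eyring–Kramers law for these rates. Attractors and saddles may be periodic orbits or stationary points. The optimal paths need be neither unique nor non-degenerate, and no smoothness of the quasipotential is assumed.

Results like Theorem 3.1 are known for Gaussian perturbations of circle maps [20] and for Anosov flows [11]. For resonances of Morse–Smale gradient flows, see [7].

Several of our tools come from earlier work. The forests in Theorem 3.2 are the $W$-graphs of Freidlin and Wentzell [12, Chapter 6], and we define rates through quasistationary distributions as in [10]. Smoothness of the quasipotential along minimisers goes back to Day and Darden [8]; see [22] for more general attractors. WKB asymptotics of the invariant density around a stable equilibrium are due to Sheu [23] and Mikami [21]. At the saddles we use Gaussian quasimodes as in [4, 17]. The main new point is to turn these quasimodes into exact sub- and supersolutions. The density near the saddle then enters only through its sign.

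Section 2 describes the setting, Section 3 states the results, and Section 4 outlines the proofs. Sections 5 to 8 contain the estimates, which are combined in Section 9. Appendix A treats linear Gaussian chains.

*Notations.* We write $\varepsilon=\sigma^2$. Smooth means $C^\infty$. The constants $c,C>0$ do not depend on $\sigma$, and all estimates are meant for small $\sigma$. We write $u\sim v$ if $u/v\to1$ as $\sigma\to0$. A quantity, or an event, is *negligible* if it, or its probability, is $O(e^{-A/\varepsilon})$ for every $A$. The product of the nonzero eigenvalues of a symmetric matrix is denoted $\det_\perp$.

## 2 Set-up

### 2.1 Deterministic system

Let $\mathcal D\subset\mathbb R^{d+1}$, $d\ge1$, be a bounded connected open set with smooth boundary. Let $f$ be a smooth vector field near $\overline{\mathcal D}$, with flow $\varphi_t$.

**Assumption 2.1 (Domain and limit sets).** The field $f$ points strictly inwards on $\partial\mathcal D$. There are finitely many hyperbolic stationary points and periodic orbits, called *critical elements*, and a smooth function $\mathcal E$ on $\overline{\mathcal D}$ such that $f\cdot\nabla\mathcal E<0$ outside their union. The function $\mathcal E$ takes different values on different critical elements. The attracting critical elements are $\Gamma_1,\dots,\Gamma_N$, with $N\ge2$.

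Connections between unstable elements are thus allowed, but cycles are not. We call the numbers $\mathcal E(O)$, for $O$ a critical element, the *critical levels*. The basins of attraction $\mathcal A_i$ of the $\Gamma_i$ are open in $\overline{\mathcal D}$, and their union is dense.

### 2.2 Stochastic system

We consider
$$dZ_t=f(Z_t)\,dt+\sigma g(Z_t)\,dW_t,$$
killed at the first time $\zeta$ at which it hits $\partial\mathcal D$.

**Assumption 2.2 (Ellipticity).** The matrix $g$ is smooth, and $D=gg^{\mathsf T}$ is positive definite on $\overline{\mathcal D}$.

Set $|p|_D^2=p\cdot Dp$ and $\Delta_D=\sum D_{kl}\partial_k\partial_l$. The generator is $\mathcal L=f\cdot\nabla+\frac\varepsilon2\Delta_D$. The action of a path is
$$I(\gamma)=\frac12\int(\dot\gamma-f(\gamma))\cdot D(\gamma)^{-1}(\dot\gamma-f(\gamma))\,dt .$$
The quasipotential $V(y,z)$ is the infimum of $I$ over paths in $\overline{\mathcal D}$, of any duration, from $y$ to $z$. For sets we also take the infimum over the endpoints.

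We use the following standard facts [12]. The function $V$ is continuous, satisfies the triangle inequality, and vanishes on $O\times O$ for each critical element $O$. One has $V(\Gamma_i,z)>0$ for $z\notin\Gamma_i$. The function $V(\cdot,\Gamma_j)$ vanishes on $\overline{\mathcal A_j}$ and is positive on $\mathcal A_l$ for $l\ne j$.

Put $H(i,j)=V(\Gamma_i,\Gamma_j)$ and $H(i,\partial)=V(\Gamma_i,\partial\mathcal D)$.

**Assumption 2.3 (Confinement).** $H_\partial:=\min_iH(i,\partial)>H_{\max}:=\max_{i\neq j}H(i,j)$.

This is variant B of the confinement assumption of [1]. See Remark 3.6 for the process without killing.

### 2.3 Random Poincaré map

**Assumption 2.4 (Sections).** The $\Gamma_i$ are periodic orbits, of periods $T_i$. The sets $\Sigma,\Sigma'\subset\overline{\mathcal D}$ are disjoint compact smooth hypersurfaces, transversal to $f$, whose boundaries meet no periodic orbit. Along every periodic orbit, crossings of $\Sigma$ and $\Sigma'$ alternate. Each $\Gamma_i$ crosses $\Sigma$ exactly once, at $x_i^\star$.

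Let $t_0$ be the time of the first visit to $\Sigma$. Given $t_n$, wait until $Z$ has visited $\Sigma'$, and let $t_{n+1}$ be the time of the next visit to $\Sigma$. Set $X_n=Z_{t_n}$ if $t_n<\zeta$, and let $X_n$ be a cemetery state $\partial$ otherwise.

The kernel $K(x,A)=\mathbb P^x\{X_1\in A\}$ acts on bounded Borel functions on $\Sigma$, with the supremum norm. Its eigenvalues $\lambda_0,\lambda_1,\dots$ are ordered by decreasing modulus and repeated according to algebraic multiplicity. The deterministic map obtained for $\sigma=0$ is denoted $\Pi$.

### 2.4 Optimal paths

The points lying on optimal routes from $\Gamma_i$ to $\Gamma_j$ form the compact set
$$\mathcal O_{ij}=\{z:V(\Gamma_i,z)+V(z,\Gamma_j)=H(i,j)\}\subset\mathcal D .$$

**Definition 2.5.** The transition $i\to j$ is *direct* if $H(i,j)<H(i,l)+H(l,j)$ for all $l\ne i,j$.

A critical element $S$ is a *gate to* $\Gamma_j$ if it has exactly one unstable direction, and its unstable manifold, with $S$ removed, has two components, one contained in $\mathcal A_j$ and one in another basin.

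The transition $i\to j$ is *regular* if every critical element in $\mathcal O_{ij}$, other than $\Gamma_i$ and $\Gamma_j$, is a gate to $\Gamma_j$.

Regular transitions are direct. Regularity means that an optimal path pauses at only one saddle. Different optimal paths may use different saddles.

### 2.5 Killed process and transition rates

Let $U_l\subset\mathcal A_l\cap\mathcal D$ be closed tubular neighbourhoods of the $\Gamma_l$. We fix them so small that, for every direct transition $i\to j$,
$$V(\Gamma_i,U_l)+V(U_l,\Gamma_j)>H(i,j)\qquad(l\ne i,j).\tag{2.1}$$
Let $\mathcal D_i$ be the component of $\mathcal D\setminus\bigcup_{l\ne i}U_l$ containing $\Gamma_i$, and let $\tau_i$ be the exit time from $\mathcal D_i$.

The quasistationary density $\varrho_i$ is the positive Dirichlet eigenfunction of $\mathcal L^*$ in $\mathcal D_i$, with $\mathcal L^*\varrho_i=-\Lambda_i\varrho_i$ and integral $1$. Under $\mathbb P^{\varrho_i}$, the time $\tau_i$ is exponential and independent of $Z_{\tau_i}$. We define the *transition rate* $r_{ij}$ by
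$$\mathbb P^{\varrho_i}\{\tau_i\in dt,\ Z_{\tau_i}\in U_j\}=r_{ij}\,e^{-\Lambda_it}\,dt.\tag{2.2}$$

## 3 Results

Assumptions 2.1 and 2.2 hold throughout.

### 3.1 Limit of the spectrum

Let $O$ be a periodic orbit, stable or not, that crosses $\Sigma$ exactly $n_O\ge1$ times. Let $\mu_1,\dots,\mu_d$ be its nontrivial Floquet multipliers, and set $J_O=\prod_{|\mu_l|>1}|\mu_l|$. The *resonances* of $O$ are the solutions $\lambda$ of
$$\lambda^{n_O}=\frac1{J_O}\prod_{|\mu_l|<1}\mu_l^{k_l}\prod_{|\mu_l|>1}\mu_l^{-k_l},\qquad k\in\mathbb N_0^d.\tag{3.1}$$
Each solution is counted once for each $O$ and each $k$. The resonance $1$ has multiplicity $N$.

Let $\rho_\star<1$ be the largest modulus of the other resonances. It is the maximum of the moduli of the multipliers $\mu_l$ of the $\Gamma_i$ and of the numbers $J_O^{-1/n_O}$ for unstable $O$.

**Theorem 3.1 (Limit of the spectrum).** *Suppose Assumption 2.4 holds, and let $r\in(0,1)$ not be the modulus of a resonance. For small $\sigma$, the spectrum of $K$ in $\{|\lambda|\ge r\}$ consists of finitely many eigenvalues. As $\sigma\to0$ they converge, with multiplicities, to the resonances in that region. On any closed subset of the region containing no resonance, $\|(\lambda-K)^{-1}\|\le\sigma^{-C}$.*

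*In particular $\lambda_0,\dots,\lambda_{N-1}\to1$, and*
$$\lim_{\sigma\to0}|\lambda_N|=\rho_\star<1 .$$
*If $\mathsf P$ is the spectral projection for $\lambda_0,\dots,\lambda_{N-1}$ and $\rho\in(\rho_\star,1)$, then*
$$\|K^n-K^n\mathsf P\|\le\sigma^{-C}\rho^n\qquad(n\ge0).\tag{3.2}$$

### 3.2 Leading eigenvalues

A *forest* is a set of arrows $i\to j$ on $\{1,\dots,N\}$ with no cycle and with at most one arrow leaving each vertex. Its cost is the sum of the $H(i,j)$ over its arrows. For $0\le k\le N-1$, let $E_k$ be the least cost of a forest with $k$ arrows, and let $\mathfrak F_k$ be the set of minimisers. Define
$$c_k=\sum_{\mathfrak f\in\mathfrak F_k}\ \prod_{(i\to j)\in\mathfrak f}T_i\,r_{ij},\qquad \mathfrak p(z)=\sum_{k=0}^{N-1}(-1)^kc_k\,z^{N-1-k}.$$

**Theorem 3.2 (Leading eigenvalues).** *Suppose Assumptions 2.3 and 2.4 hold. The forests in $\mathfrak F_k$ contain only direct transitions. The roots $\nu_1,\dots,\nu_{N-1}$ of $\mathfrak p$ can be labelled so that*
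$$1-\lambda_k\sim\nu_k\qquad(1\le k\le N-1).$$
*Moreover $1-\lambda_0=O(e^{-c/\varepsilon}\min_k|\nu_k|)$.*

The chain conditioned on survival, which is the one considered in variant B of [1], has eigenvalues $\lambda_k/\lambda_0$. They therefore have the same asymptotics.

### 3.3 Eyring–Kramers law

Here we require Assumption 2.3 but not Assumption 2.4, so the $\Gamma_l$ may be stationary points. Fix a regular transition $i\to j$, and write
$$H=H(i,j),\quad\mathcal O=\mathcal O_{ij},\quad V=V(\Gamma_i,\cdot),\quad\bar V=V(\cdot,\Gamma_j),\quad\mathcal I=\mathcal O\cap\{0<V<H\}.$$
Where $V$ or $\bar V$ is smooth, set
$$b=f+D\nabla V,\qquad\bar b=f-D\nabla\bar V .$$

Let $\Omega$ be the set of points whose backward $b$-orbit converges to $\Gamma_i$, staying in the open part of $\mathcal D_i\cap\{V<H\}$ where $V$ is smooth. Let $\bar\Omega$ be the set of points whose forward $\bar b$-orbit converges to a gate in $\mathcal O$, staying in the open part of $\{0<\bar V<H_\partial-V\}$ where $\bar V$ is smooth.

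**Proposition 3.3.** *The sets $\Omega$ and $\bar\Omega$ are open, with $\Gamma_i\cup\mathcal I\subset\Omega$ and $\mathcal I\subset\bar\Omega$. The set $\mathcal I$ is a nonempty union of common orbits of $b$ and $\bar b$, called instantons. The Hessian $\nabla^2V$ is positive definite transversally to $\Gamma_i$.*

*There is a unique smooth $a>0$ on $\Omega$ such that*
$$\operatorname{div}(ab)=\tfrac12a\,\Delta_DV,\qquad\int_{\Gamma_i}\frac{a\,ds}{\sqrt{\det_\perp\nabla^2V}}=1,\tag{3.3}$$
*where $ds$ is arc length, or a unit mass if $\Gamma_i$ is a point. If $z_t$ denotes the $\bar b$-orbit of $z$, then*
$$\bar a(z)=\lim_{t\to\infty}\frac1{\sqrt{2\bar V(z_t)}}\exp\Big(-\frac12\int_0^t\Delta_D\bar V(z_s)\,ds\Big)\tag{3.4}$$
*defines a smooth positive function on $\bar\Omega$.*

Fix any $h\in(0,H)$, and set $\mathcal I_h=\mathcal I\cap\{V=h\}$. This compact set contains one point of each instanton. Let $\mathcal C$ be a small compact neighbourhood of $\mathcal I_h$ in the hypersurface $\{V=h\}$, with unit normal $\mathbf n$ and area element $dA$. Let $d_i$ be the codimension of $\Gamma_i$.

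**Theorem 3.4 (Eyring–Kramers law).** *For every regular transition,*
$$r_{ij}\sim\frac{(2\pi\sigma^2)^{(1-d_i)/2}}{2\pi}\int_{\mathcal C}a\,\bar a\,|b\cdot\mathbf n|\;e^{-(V+\bar V)/\sigma^2}\,dA.\tag{3.5}$$
*Call the transition non-degenerate if $\nabla^2(V+\bar V)$ has rank $d$ on $\mathcal I_h$. In that case $\mathcal I_h$ is finite, and with*
$$C_{ij}=\sum_{z\in\mathcal I_h}\frac{a(z)\,\bar a(z)\,|b(z)|}{\sqrt{\det_\perp\nabla^2(V+\bar V)(z)}}$$
*one has*
$$r_{ij}\sim\begin{cases}\dfrac{C_{ij}}{\sqrt{2\pi}}\;\sigma\,e^{-H(i,j)/\sigma^2}&\text{if }\Gamma_i\text{ is a periodic orbit},\\[2ex]\dfrac{C_{ij}}{2\pi}\;e^{-H(i,j)/\sigma^2}&\text{if }\Gamma_i\text{ is a stationary point}.\end{cases}\tag{3.6}$$

**Corollary 3.5 (Sharp eigenvalue asymptotics).** *In the setting of Theorem 3.2, suppose that the transitions occurring in the $\mathfrak F_k$ are regular and non-degenerate. Put $\hat c_k=\sum_{\mathfrak f\in\mathfrak F_k}\prod_{(i\to j)\in\mathfrak f}(T_iC_{ij}/\sqrt{2\pi})$. Then, up to labelling,*
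$$1-\lambda_k\sim\alpha_k\,\sigma\,e^{-\Delta_k/\sigma^2}\qquad(1\le k\le N-1).$$
*The $\Delta_k$ are the slopes of the lower convex hull of $l\mapsto E_l$. The $\alpha_k$ belonging to a slope $\Delta$ are the nonzero roots of $\sum_l(-1)^l\hat c_l\,\alpha^{N-1-l}$, where the sum runs over the $l$ that minimise $E_l-l\Delta$.*

*If $E_l-E_{l-1}$ is strictly increasing in $l$, these eigenvalues are real and simple, and*
$$1-\lambda_k\sim\frac{\hat c_{N-k}}{\hat c_{N-k-1}}\;\sigma\,e^{-(E_{N-k}-E_{N-k-1})/\sigma^2}.$$

**Remark 3.6.** Suppose that the process is not killed, but continues outside $\mathcal D$ and is recurrent, as in variant A of [1]. Under the same assumptions, Theorems 3.1 and 3.2 and Corollary 3.5 hold for the resulting stochastic kernel, with $\lambda_0=1$.

### 3.4 Discussion

For $N=2$, Theorem 3.2 reads $1-\lambda_1\sim T_1r_{12}+T_2r_{21}$. Both transitions are regular if every unstable critical element is a gate between the two basins.

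If $d=1$ and $\mathcal D$ is an annulus without stationary points, every direct transition is regular. Indeed, stable and unstable orbits are then nested and alternate. A direct transition joins two neighbouring stable orbits, and the orbit between them is a gate. Visiting any other critical element has a positive extra cost. In this case Theorems 3.1, 3.2 and 3.4 describe all eigenvalues to leading order, with no further hypothesis.

As a check, take $dx=-U'(x)\,dt+\sigma\,dW$ with an independent phase of unit speed and period $T$. For a minimum $x_i$ and an adjacent maximum $s$, one finds $a=\sqrt{2U''(x_i)}/T$ and $\bar a=\sqrt{|U''(s)|/2}\,/|U'|$. The function $V+\bar V$ is constant on $\mathcal C$, and (3.5) gives Kramers' prefactor $\sqrt{U''(x_i)|U''(s)|}/2\pi$. The factor $\sigma$ in (3.6) appears when transitions prefer isolated phases, as predicted for driven systems in [16].

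We do not obtain prefactors for direct transitions that are not regular, for instance when an optimal path pauses at several saddles in succession. Our relative errors are $o(1)$ and are not quantified. We also ask for more than [1] in three respects: smooth coefficients, hyperbolic unstable elements, and a strictly inward field on $\partial\mathcal D$.

## 4 Outline of the proof

Up to exponentially small errors, $\mathcal E$ decreases along the chain. Hence $K$ is almost block triangular, with one nonzero diagonal block for each periodic orbit meeting $\Sigma$. At scale $\sigma$, each block is close to a linear Gaussian kernel. In a suitable weighted norm it is a small operator plus one of finite rank. Its eigenvalues are therefore zeros of a finite determinant, which converges. This gives Theorem 3.1.

By (3.2), the $N$ leading eigenvalues can be read from the transition probabilities over $m\approx e^{\kappa/\varepsilon}$ steps, with $\kappa$ small. This time is long enough to hide the effects of the first and last steps, and short enough for repeated transitions to be unlikely. For direct transitions the probabilities are thus close to $mT_ir_{ij}$, which gives Theorem 3.2.

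For Theorem 3.4, let $\psi$ be smooth, equal to $1$ on $U_j$ and to $0$ on the rest of $\partial\mathcal D_i$. The mean occupation measure up to time $\tau_i$ under $\mathbb P^{\varrho_i}$ is $\varrho_i/\Lambda_i$. Dynkin's formula therefore gives
$$r_{ij}=\int(\mathcal L\psi)\,\varrho_i+\Lambda_i\int\psi\,\varrho_i.\tag{4.1}$$
We use two such functions, for which $\mathcal L\psi$ has opposite signs near the gates. Discarding that region gives an upper and a lower bound. Both involve $\varrho_i$ only near compact parts of the instantons, where we can compute it, and the two bounds agree.

## 5 Regularity of the quasipotentials

The Hamiltonian associated with $I$ is $\mathcal H(z,p)=f\cdot p+\frac12|p|_D^2$.

### 5.1 Local solutions of the Hamilton–Jacobi equation

**Lemma 5.1.** *Near a critical element $O$ there are smooth functions $V_O,\bar V_O$, vanishing on $O$, such that the graphs of $\nabla V_O$ and $-\nabla\bar V_O$ are the local unstable and stable manifolds of $O\times\{0\}$ for the Hamiltonian flow. Both graphs lie in $\{\mathcal H=0\}$.*

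*The function $\bar V_O$ vanishes with its gradient on the local stable manifold of $O$, and its Hessian is positive definite transversally to that manifold. The same holds for $V_O$ and the unstable manifold of $O$.*

*Proof.* Along $O\times\{0\}$ the linearised equations are
$$\dot\xi=(\partial f)\xi+D\pi,\qquad\dot\pi=-(\partial f)^{\mathsf T}\pi.$$
So $O\times\{0\}$ is hyperbolic (within $\{\mathcal H=0\}$ if $O$ is periodic), and its stable manifold is smooth of dimension $d+1$. Along its tangent vectors, $\xi$ stays bounded and $\pi\to0$ as $t\to\infty$. The flow preserves the symplectic form, so the manifold is Lagrangian.

At points of $O\times\{0\}$, the identity $\frac d{dt}(\xi\cdot\pi)=|\pi|_D^2$ gives
$$-\xi(0)\cdot\pi(0)=\int_0^\infty|\pi|_D^2\,dt.\tag{5.1}$$
Thus no nonzero tangent vector has $\xi(0)=0$. The manifold is therefore locally the graph of a closed one-form. This form vanishes on $O$, so it is exact, and we write it as $-d\bar V_O$.

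By (5.1), $\nabla^2\bar V_O\ge0$ on $O$, and its kernel is the tangent space of the stable manifold of $O$. The gradient vanishes on that manifold, because orbits of $f$ are Hamiltonian orbits with $p=0$. Reversing time gives $V_O$. ∎

In particular, $O$ is a hyperbolic attractor for both $f-D\nabla\bar V_O$ and $-(f+D\nabla V_O)$. We shall use a standard property of the flow $\phi_t$ near a hyperbolic attracting critical element. It follows by induction from the variational equations, with the asymptotic phase as a coordinate in the periodic case.

> **(F)** On compact subsets of the basin, each spatial derivative of $\phi_t$ is bounded uniformly in $t\ge0$. If $u$ is smooth and vanishes on $O$, then $u\circ\phi_t\to0$ exponentially fast in every $C^k$ norm.

### 5.2 Calibrated curves

Fix a regular transition, with the notation of Section 3.3. A curve is *calibrated* for $V$ if its action on each interval $[s,t]$ equals $V(\gamma_t)-V(\gamma_s)$. It is calibrated for $\bar V$ if this action equals $\bar V(\gamma_s)-\bar V(\gamma_t)$.

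Take almost minimising paths from $\Gamma_i$ to $z$, and prolong them into the past along $\Gamma_i$. By compactness and lower semicontinuity of $I$, a subsequence converges to a $V$-calibrated curve on $(-\infty,0]$ ending at $z$. This curve stays in $\mathcal D$ if $V(z)<H_\partial$. In the same way there is a $\bar V$-calibrated curve on $[0,\infty)$ starting at $z$. It stays in $\mathcal D$ if $V(z)+\bar V(z)<H_\partial$.

These curves minimise the action with free duration. By Tonelli's regularity theorem, they are projections of Hamiltonian orbits $(\gamma,p)$ in $\{\mathcal H=0\}$. Their action is $\int p\cdot\dot\gamma=\frac12\int|p|_D^2$. At points of smoothness, calibration forces $p=\nabla V$ and $p=-\nabla\bar V$ respectively. Hence, at such points,
$$\mathcal H(z,\nabla V)=0,\qquad\mathcal H(z,-\nabla\bar V)=0.\tag{5.2}$$

The part of $\{\mathcal H=0\}$ over $\overline{\mathcal D}$ is compact, and $|\dot p|\le C|p|$ on it. So $p$ vanishes either identically or nowhere, $\sup|p|^2\le CI(\gamma)$, and $p\to0$ at infinity.

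For large $|t|$, therefore, $\mathcal E(\gamma_t)$ can cross a given non-critical level only downwards, and so it converges. The limit set of $\gamma$ is then a $\varphi_t$-invariant subset of a level set of $\mathcal E$. Hence it is a critical element.

**Lemma 5.2.** *Each point of $\mathcal O$ has exactly one backward and one forward calibrated curve, and together they form a Hamiltonian orbit lying over $\mathcal O$. The set $\mathcal I$ is a nonempty union of such curves. Along each of them $p\ne0$, and the curve runs from $\Gamma_i$ to a gate inside $\mathcal D_i$. Moreover*
$$\{V\le H,\ \bar V=0\}\subset\mathcal A_j\cup\{\text{gates in }\mathcal O\}.\tag{5.3}$$

*Proof.* Join any backward calibrated curve to any forward one at $z\in\mathcal O$. The triangle inequality gives $V+\bar V\le H$ along the resulting curve. Since $V+\bar V\ge H$ everywhere, the curve lies in $\mathcal O$ and is calibrated for both functions. It is therefore a Hamiltonian orbit. As the two halves were chosen independently, each is unique.

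The two limit sets are critical elements in $\mathcal O$. By regularity, $V=H$ on all such elements except $\Gamma_i$.

If $p\ne0$, then $V$ increases strictly from $0$ to $H$. The curve avoids $\mathcal A_j$, where $\bar V=0$, so it ends at a gate. By (2.1) it stays in $\mathcal D_i$.

If $p\equiv0$, then $V$ is constant along the curve, equal to $0$ or $H$. In the second case the curve is an orbit of $f$ issued from a gate or from $\Gamma_j$. It thus lies in a gate or in a basin, and $\bar V=0$ forces that basin to be $\mathcal A_j$. This proves (5.3).

Finally, almost optimal paths from $\Gamma_i$ to $\Gamma_j$ cross $\{V=h\}$. Any limit of the crossing points lies in $\mathcal I_h$. ∎

The local stable manifold of a gate $S$ is a two-sided hypersurface. Lemma 5.1 thus gives $\bar V_S=\frac12\ell^2$, with $\ell$ smooth and $\nabla\ell\ne0$. The Hamilton–Jacobi equation becomes
$$f\cdot\nabla\ell=\tfrac12\ell\,|\nabla\ell|_D^2.\tag{5.4}$$
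Orbits starting near $S$ with $\ell\ne0$ leave along one of the two unstable branches. We choose the sign of $\ell$ so that, near $S$, the set $\{\ell>0\}$ lies in $\mathcal A_j$ and $\{\ell<0\}$ lies in another basin.

**Lemma 5.3.** *One has $V=V_{\Gamma_i}$ near $\Gamma_i$. Near a gate $S\subset\mathcal O$, one has $\bar V=\frac12\ell^2$ on $\{\ell\le0\}$.*

*Proof.* For $z$ near $\Gamma_i$, a backward calibrated curve stays in $\{V\le V(z)\}$ and has small momentum. Its lift thus lies in the local unstable manifold, and $V(z)=\int p\cdot\dot\gamma=V_{\Gamma_i}(z)$.

On $\{\ell=0\}$ we have $\bar V=0$. On $\{\ell<0\}$ the previous argument applies, once we know that forward calibrated curves starting close enough to $S$ stay in a given small neighbourhood $G$ of $S$.

Suppose instead that such curves, starting at points $z_n\to S$, leave $G$. Their momenta tend to $0$ uniformly. Their first exit points therefore accumulate at some $z'\in\partial G$ on the unstable manifold of $S$, with $\bar V(z')=0$. Hence $z'\in\mathcal A_j$.

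So one of the curves enters $\mathcal A_j$, where its momentum vanishes. That curve is then an orbit of $f$, and $z_n\in\mathcal A_j$. This contradicts $\ell(z_n)<0$. ∎

### 5.3 Proof of Proposition 3.3

*Smoothness.* By Lemmas 5.1 and 5.3, $\Omega$ is an open neighbourhood of $\Gamma_i$, and $\nabla^2V$ is as claimed. Let $\gamma$ be an instanton with $\gamma_t\in\Omega$ for all $t<s$. To prove $\mathcal I\subset\Omega$, it suffices to show that $V$ is smooth near $\gamma_s$.

For $t<s$ and small $y$, consider the path $u\mapsto\gamma_u+(1-|u-t|)y$. Let $I_-(y)$ and $I_+(y)$ be its actions on $[t-1,t]$ and $[t,t+1]$. Then
$$V(\gamma_{t+1})-I_+(y)\le V(\gamma_t+y)\le V(\gamma_{t-1})+I_-(y),$$
with equalities at $y=0$. So $\nabla^2V(\gamma_t)$ remains bounded as $t\uparrow s$.

Let $\mathcal M$ be the image, under the time-one Hamiltonian flow, of the graph of $\nabla V$ near $\gamma_{s-1}$. Its tangent space at $(\gamma_s,p_s)$ is the limit of the graphs of the $\nabla^2V(\gamma_t)$, and so is itself a graph. Hence $\mathcal M$ projects diffeomorphically near this point.

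Now let $z\to\gamma_s$. By compactness and the uniqueness in Lemma 5.2, the final momenta of the backward calibrated curves $\gamma^z$ tend to $p_s$. For $z$ near $\gamma_s$, the lift of $\gamma^z$ thus ends on $\mathcal M$, and depends smoothly on $z$. Therefore $V(z)=V(\gamma^z_{-1})+I(\gamma^z|_{[-1,0]})$ is smooth.

The same argument with time reversed, starting from Lemma 5.3 at the gate, shows that $\bar\Omega$ is open and contains $\mathcal I$.

*The amplitude $a$.* The equation in (3.3) reads $b\cdot\nabla\log a=-u$, where $u=\operatorname{div}b-\frac12\Delta_DV$. On $\Gamma_i$ one has $u=\frac12(\operatorname{div}b+\operatorname{div}f)$.

If $\Gamma_i$ is periodic, its multipliers for $b$ are the inverses of those for $f$. By Liouville's formula, $u$ has time average zero on $\Gamma_i$. If $\Gamma_i$ is a point, the eigenvalues are opposite, and $u$ vanishes there.

In both cases there is a smooth $u_0$ such that $u_1=u+b\cdot\nabla u_0$ vanishes on $\Gamma_i$. Let $\phi_t$ be the flow of $-b$. By (F), $\log a=u_0-\int_0^\infty u_1\circ\phi_t\,dt$ is a smooth solution. Two solutions differ by a continuous first integral of $b$, hence by a constant.

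*The amplitude $\bar a$.* Near a gate, let $\phi_t$ be the flow of $f-\ell D\nabla\ell$. This field equals $\bar b$ on $\{\ell<0\}$. By (F),
$$\ell_1=\frac12\int_0^\infty(\Delta_D\ell)\circ\phi_t\;\exp\Big(-\frac12\int_0^t|\nabla\ell|_D^2\circ\phi_s\,ds\Big)dt$$
is smooth, and it solves
$$(f-\ell D\nabla\ell)\cdot\nabla\ell_1-\tfrac12|\nabla\ell|_D^2\,\ell_1+\tfrac12\Delta_D\ell=0.\tag{5.5}$$
By (5.4) and (5.5), on $\{\ell<0\}$ the function
$$\bar a=\frac{e^{-\ell\ell_1}}{|\ell|}\qquad\text{satisfies}\qquad\bar b\cdot\nabla\bar a=\tfrac12\bar a\,\Delta_D\bar V.\tag{5.6}$$
Since $\bar a\sqrt{2\bar V}\to1$ at the gate, this function is the limit (3.4). The transport equation in (5.6) extends it smoothly to $\bar\Omega$. ∎

## 6 Sample-path estimates

Extend $f$ and $D$ to $\mathbb R^{d+1}$, with bounded derivatives and uniform ellipticity. For fixed $T>0$, the following facts hold uniformly in $z,z'\in\overline{\mathcal D}$.

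* **(S1)** The variable $\sigma^{-1}\sup_{t\le T}|Z_t-\varphi_t(z)|$ has bounded moments of all orders. For fixed $\eta>0$, it exceeds $\eta/\sigma$ with probability at most $e^{-c/\varepsilon}$. The process $\sigma^{-1}(Z_t-\varphi_t(z))$ converges in law to a Gaussian process, non-degenerate at positive times.
* **(S2)** The large-deviation principle with action $I$ holds on $[0,T]$.
* **(S3)** The laws of $Z_T$ started at $z$ and at $z'$ differ by at most $C|z-z'|/\sigma$ in total variation.

For (S1) and (S2) see [12]. The bound (S3) follows from the Bismut–Elworthy–Li formula [24]. All three persist if a smooth term of order $\varepsilon$ is added to the drift. Statements below about the chain $X_n$ use Assumption 2.4.

### 6.1 Return to the stable orbits

**Lemma 6.1.** *Let $U$ be a neighbourhood of $\bigcup_l\Gamma_l$, and let $B\subset\Sigma$ be a neighbourhood of $\{x_1^\star,\dots,x_N^\star\}$. Uniformly in the initial condition, the following hold outside a negligible event.*

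*(a) The process visits $U$, or is killed, before time $\varepsilon^{-2}$.*

*(b) The chain completes a step in $B$, or is killed, before time $\varepsilon^{-2}$ and within $\varepsilon^{-2}$ steps.*

*The same holds when counting from any stopping time.*

*Proof.* Near an unstable element $O$, Lemma 5.1 gives $f\cdot\nabla\bar V_O=\frac12|\nabla\bar V_O|_D^2\ge c\bar V_O$ and $\Delta_D\bar V_O\ge c$. The function $u_O=\sqrt{\bar V_O+\varepsilon}$ has bounded gradient, and
$$\mathcal Lu_O\ge\frac1{2u_O}\Big(\frac14|\nabla\bar V_O|_D^2+\frac\varepsilon2\Delta_D\bar V_O\Big)\ge c\,u_O\ge c\,\sigma .$$
Let $\chi_O$ be cutoff functions with small disjoint supports, equal to $1$ near $O$. We have $\mathcal L\mathcal E\le C\varepsilon$ everywhere, and $\mathcal L\mathcal E\le-c$ away from the critical elements. For a small fixed $\eta>0$, it follows that
$$\mathcal L\Big(\mathcal E-\eta\sum_O\chi_Ou_O\Big)\le-c\,\sigma\qquad\text{outside }U.$$
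The mean hitting time of $U\cup\partial\mathcal D$ is thus at most $C/\sigma$.

We may take $U$ small. By (S1), from $U$ the chain then completes a step in $B$ within bounded time, with probability $1-o(1)$. Since $\Sigma$ and $\Sigma'$ are disjoint, (S1) also bounds the number of steps in a unit time interval, up to probability $e^{-c/\varepsilon}$.

So an attempt limited to $C/\sigma$ time units and $C/\sigma$ steps succeeds with probability at least $\frac12$. The failure of $c\,\varepsilon^{-3/2}$ successive attempts is negligible. ∎

### 6.2 Large deviations over long times

Let $n_\star$ be the number of critical elements.

**Lemma 6.2.** *For closed $F\subset\overline{\mathcal D}$, uniformly in $z$ and $t\ge1$,*
$$\mathbb P^z\{Z\text{ visits }F\text{ during }[0,t\wedge\zeta]\}\le t^{n_\star}e^{-[V(z,F)-o(1)]/\varepsilon}.$$

*Proof.* Fix $\eta>0$. Choose disjoint open neighbourhoods $G_O$ of the critical elements, with $V<\eta$ on $\overline{G_O}\times\overline{G_O}$. Mark the integer times at which $Z$ lies in some $G_O$.

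Every orbit of $f$ has a marked time within a bounded delay. By (S1) and the Markov property, $T$ given consecutive integers before $\zeta$ are all unmarked with probability at most $e^{-cT/\varepsilon}$, for $T$ large. Fix $T$ with $cT>\max V$. We may then discard all paths with such a gap before time $t$.

Stop a remaining path when it reaches $F$. Its first marked time lies in some $G_O$. Erase the path from this time to the last marked time in the same $G_O$. Repeat the operation from the next marked time, and so on.

At most $n_\star+1$ pieces remain, each of duration at most $T+1$. They lead from $z$ to $F$ through a sequence of distinct sets $G_O$. There are at most $Ct^{n_\star}$ choices for this sequence and for the integer times that delimit the pieces. For each choice, the Markov property, (S2) and the triangle inequality bound the probability by $e^{-[V(z,F)-C\eta]/\varepsilon}$, where this last $C$ depends only on $n_\star$. ∎

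### 6.3 Counting steps

**Lemma 6.3.** *For each $\eta>0$ there is $\kappa_0>0$ such that, if $\varepsilon^{-5}\le n\le e^{\kappa_0/\varepsilon}$, the following hold outside a negligible event. The time $t_0$ and each of the first $n$ steps, stopped at $\zeta$, last at most $\varepsilon^{-2}$. Moreover*
$$\{\tau_i\le n(T_i-2\eta)\}\subset\{\tau_i\le t_n\}\subset\{\tau_i\le n(T_i+2\eta)\}.\tag{6.1}$$

*Proof.* The first claim follows from Lemma 6.1 and a union bound.

Choose a closed neighbourhood $B_i\subset\Sigma$ of $x_i^\star$, mapped into its interior by $\Pi$, on which the deterministic return time is within $\eta/2$ of $T_i$. Call a step from $B_i$ *bad* if it does not end in $B_i$, or if its duration differs from $T_i$ by more than $\eta$.

By (S1), a step is bad with conditional probability at most $e^{-2\kappa_0/\varepsilon}$, for some $\kappa_0>0$. The probability of at least $1/\varepsilon$ bad steps among the first $n$ is therefore at most $e^{-\kappa_0/\varepsilon^2}$.

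At the start, and after each bad step, Lemma 6.1 brings the chain to $B_i$ within $\varepsilon^{-2}$ steps and time units, unless $\tau_i$ occurs first. So outside a negligible event,
$$|t_k-kT_i|\le\eta k+C\varepsilon^{-3}\qquad\text{for all }k\le n\text{ with }t_k<\tau_i.$$
Together with the first claim, this gives (6.1). ∎

### 6.4 Monotonicity

Fix $s_0>0$ with $2s_0\sup|f|<\operatorname{dist}(\Sigma,\Sigma')$.

**Lemma 6.4.** *For each $\eta>0$, uniformly in $x\in\Sigma$,*
$$K\big(x,\{\mathcal E>\mathcal E(\varphi_{s_0}(x))+3\eta\}\big)\le e^{-c/\varepsilon}.$$

*Proof.* From a fixed finite set of non-critical levels, choose $e$ with $\eta\le e-\mathcal E(\varphi_{s_0}(x))\le2\eta$. The map $\varphi_1$ sends $\{\mathcal E\le e\}$ into a compact subset of $\{\mathcal E<e\}$.

Apply (S1) on $[0,s_0]$ and on the next $\lceil\varepsilon^{-2}\rceil$ unit intervals. Up to probability $e^{-c/\varepsilon}$, we have $t_1>s_0$, and $\mathcal E(Z_t)\le e+\eta$ for $s_0\le t\le\varepsilon^{-2}\wedge\zeta$. Lemma 6.1 completes the proof. ∎

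## 7 The quasistationary density

Assumption 2.3 holds in this section.

**Lemma 7.1.** *One has $\Lambda_i\le e^{-c/\varepsilon}$. For closed $F$ and $t\ge1$,*
$$\mathbb P^{\varrho_i}\{Z\text{ visits }F\text{ during }[0,t\wedge\zeta]\}\le t^{n_\star}e^{-[V(\Gamma_i,F)-o(1)]/\varepsilon}.\tag{7.1}$$
*For closed $F$ and continuous $u$,*
$$\int_Fe^{-u/\varepsilon}\varrho_i\le\exp\Big(-\frac{\min_F[V(\Gamma_i,\cdot)+u]-o(1)}\varepsilon\Big).\tag{7.2}$$
*If $i\to j$ is direct, then $r_{ij}=e^{-[H(i,j)+o(1)]/\varepsilon}$.*

*Proof.* Take a small open neighbourhood $U$ of $\Gamma_i$ and a time $T$ with $\varphi_T(\overline U)\subset U$. Quasistationarity and (S1) give $e^{-\Lambda_iT}\varrho_i(U)\ge(1-e^{-c/\varepsilon})\varrho_i(U)$. This bounds $\Lambda_i$.

Let $s=\varepsilon^{-2}$. Conditionally on $\{\tau_i>s\}$, an event of probability $1-o(1)$, the process after time $s$ again has law $\mathbb P^{\varrho_i}$. By Lemma 6.1(a), outside a negligible event it has visited any prescribed neighbourhood of $\Gamma_i$ before time $s$. Lemma 6.2 now gives (7.1). In particular (7.1) bounds $\varrho_i(F)$, and (7.2) follows by covering $F$ with small closed sets.

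The upper bound on $r_{ij}$ follows from (2.2) and (7.1). For a direct transition, almost optimal paths avoid $\partial\mathcal D$ and the $U_l$ with $l\ne i,j$, by Assumption 2.3 and (2.1). Since $\varrho_i$ concentrates on $\Gamma_i$, the lower bound follows from (2.2) and (S2). ∎

**Proposition 7.2.** *In the setting of Section 3.3, uniformly on compact subsets of $\Omega$,*
$$\varrho_i\sim\varrho^\star:=(2\pi\varepsilon)^{-d_i/2}\,a\,e^{-V/\varepsilon}.$$

*Proof.* **Step 1: an equation for the ratio.** By (5.2) and (3.3), $\mathcal L^*\varrho^\star=O(\varepsilon)\varrho^\star$ locally in $\Omega$. Since $\Lambda_i$ is exponentially small, $v=\varrho_i/\varrho^\star$ satisfies
$$\tilde{\mathcal L}v=O(\varepsilon)\,v,\qquad\tilde{\mathcal L}=(-b+O(\varepsilon))\cdot\nabla+\tfrac\varepsilon2\Delta_D .$$
Let $Y$ be the diffusion generated by $\tilde{\mathcal L}$. Fix a compact neighbourhood $\Omega_0\subset\Omega$ of $\Gamma_i$. Fix also a compact $\Omega_1\subset\Omega$ whose interior contains the closure of the union of the forward $(-b)$-orbits from $\Omega_0$. Let $\zeta_1$ be the exit time of $Y$ from $\Omega_1$. By (S1), $\mathbb P^z\{\zeta_1\le1/\varepsilon\}\le e^{-c/\varepsilon}$ for $z\in\Omega_0$.

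On balls of radius $\varepsilon$, the function $\varrho_i$ satisfies Harnack's inequality with a constant independent of $\varepsilon$, as one sees by rescaling. Together with (7.2), this gives $v\le e^{o(1)/\varepsilon}$ on $\Omega_1$.

Fix a small $\kappa>0$. For $z\in\Omega_0$ and any stopping time $\tau\le\kappa/\varepsilon$, the Feynman–Kac formula now gives
$$v(z)=e^{O(\kappa)}\,\mathbb E^z[v(Y_\tau);\ \tau<\zeta_1]+o(1).\tag{7.3}$$

**Step 2: hitting a small ball.** Let $B$ be the ball of radius $\kappa\sigma$ around a fixed point of $\Gamma_i$, and let $\tau_B$ be its hitting time. We claim that, for some $c=c(\kappa)>0$,
$$\mathbb P^z\{\tau_B\wedge\zeta_1>\kappa/\varepsilon\}\le e^{-c/\varepsilon}\qquad(z\in\Omega_0).\tag{7.4}$$

The gradient of $V$ does not vanish on $\Omega\setminus\Gamma_i$, since a momentum that vanishes once vanishes identically. Thus $b\cdot\nabla V=\frac12|\nabla V|_D^2\ge cV$ on $\Omega_1$, and $\tilde{\mathcal L}V\le-cV+C\varepsilon$.

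Let $T$ be one plus the period of $\Gamma_i$, or $T=1$ for a point. For some $\vartheta<1$ and $C_1$, we obtain
$$\mathbb E^z[V(Y_T)/\varepsilon;\ T<\zeta_1]\le\vartheta\,V(z)/\varepsilon+C_1 .$$
Put $R=2C_1/(1-\vartheta)$. If $V(z)\le R\varepsilon$, the $(-b)$-orbit of $z$ passes within $O(\sigma)$ of $B$ at some time in $[1,T]$. By the Gaussian limit in (S1), $\mathbb P^z\{\tau_B\le T\}\ge c_\kappa>0$ for such $z$.

Set $u=1+\beta V/\varepsilon$, with $\beta=c_\kappa/(2C_1)$. Treating the cases $V\le R\varepsilon$ and $V>R\varepsilon$ separately, we get
$$\mathbb E^z[u(Y_T);\ T<\tau_B\wedge\zeta_1]\le\vartheta_\kappa\,u(z)\qquad(z\in\Omega_1),$$
with $\vartheta_\kappa<1$ independent of $\sigma$. Since $1\le u\le C/\varepsilon$, iteration proves (7.4).

**Step 3: conclusion.** Apply (7.3) with $\tau=\tau_B\wedge(\kappa/\varepsilon)$. By (7.4) and the bound on $v$,
$$e^{-C\kappa}\inf_Bv-o(1)\le v\le e^{C\kappa}\sup_Bv+o(1)\qquad\text{on }\Omega_0.$$
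Next apply (7.3) with $\tau=1$ to two points of $B$. From these points, $Y_1\in\Omega_0$ up to probability $e^{-c/\varepsilon}$. So (S3) gives
$$\sup_Bv-\inf_Bv\le C\kappa\sup_{\Omega_0}v+o(1).$$
Hence $\sup_{\Omega_0}v\le(1+C\kappa)\inf_{\Omega_0}v+o(1)$, with $C$ independent of $\kappa$.

Finally, $\int_{\Omega_0}\varrho^\star\to1$ by (3.3) and Laplace's method, and $\int_{\Omega_0}v\varrho^\star\to1$ by (7.2). As $\kappa$ is arbitrary, $v\to1$ uniformly on $\Omega_0$. ∎

## 8 Spectral properties near a periodic orbit

**Proposition 8.1.** *Suppose Assumption 2.4 holds. Let $O$ be a periodic orbit meeting $\Sigma$, and let $G\subset\Sigma$ be any sufficiently small Borel neighbourhood of $O\cap\Sigma$. The statements of Theorem 3.1 on convergence of eigenvalues and on the resolvent hold for $K_G=\mathbb 1_GK\mathbb 1_G$, with the resonances of $O$ only.*

*Proof.* **Step 1: rescaling.** Near each point of $O\cap\Sigma$, choose coordinates $x=(x^s,x^u)$ in which the local stable and unstable manifolds of $\Pi$ are the coordinate subspaces. In adapted norms,
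$$|(\Pi x)^s|\le\theta|x^s|,\qquad|(\Pi x)^u|\ge\theta^{-1}|x^u|,\qquad\theta<1.\tag{8.1}$$
Put $\xi=x/\sigma$ and $|\xi|=\max(|\xi^s|,|\xi^u|)$.

Let $T$ exceed the deterministic return times. By transversality, outside an event of probability $e^{-c/\varepsilon}$ we have $|X_1-\Pi x|\le C\sup_{t\le T}|Z_t-\varphi_t(x)|$. By (S1), the variable $\Xi=(X_1-\Pi x)/\sigma$ has bounded moments off that event.

Also by (S1), the finite-dimensional distributions of the rescaled chain converge to those of a chain on $n_O$ copies of $\mathbb R^d$. A step of this limit chain applies the linearisation of $\Pi$ and adds a non-degenerate centred Gaussian variable. Denote its kernel by $K_0$.

**Step 2: a weight.** Let
$$w(\xi)=\Big(\frac{R+|\xi^s|}{R+|\xi^u|}\Big)^\alpha,\qquad\|\phi\|_w=\sup\frac{|\phi|}w,\qquad A=\{|\xi|\le R\}.\tag{8.2}$$
On $G$ we have $\sigma^C\le w\le\sigma^{-C}$. By (8.1), the deterministic step does not increase $w$. Outside $A$ it multiplies $w$ by at most $\theta_1^\alpha$, where $\theta_1=(1+\theta)/2$. Moreover
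$$w(\xi+\Xi)\le w(\xi)(1+|\Xi|/R)^{2\alpha}.$$

Choose an integer $k$ with $\theta^k<r/2$. Then choose $\alpha>k+d$ with $3\theta_1^\alpha\le r/2$. Finally choose $R$ so large that $(1+|\Xi|/R)^{2\alpha}$ has expectation at most $2$. The exceptional event contributes at most $\sigma^{-C}e^{-c/\varepsilon}$, so
$$K_Gw\le\tfrac r2\,w\quad\text{outside }A,\qquad K_G(w^2)\le C\quad\text{on }A.\tag{8.3}$$

**Step 3: a finite determinant.** Let $\xi,\xi'\in A$ lie in the same chart. By (S3) and the Markov property at time $s_0$, the measures $K_G(\xi,\cdot)$ and $K_G(\xi',\cdot)$ differ by at most $C|\xi-\xi'|+o(1)$ in total variation. The Cauchy–Schwarz inequality and (8.3) then give
$$|K_G\phi(\xi)-K_G\phi(\xi')|\le C\big(|\xi-\xi'|+o(1)\big)^{1/2}\|\phi\|_w .$$

Partition $A$, independently of $\sigma$, into finitely many small cells $A_p$ with boundaries of measure zero. Choose points $\xi_p\in A_p$, and set
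$$K^\star\phi=\sum_p\mathbb 1_{A_p}\,K_G\phi(\xi_p),\qquad Q=K_G-K^\star .$$
If the cells are small enough, then $\|Q\|_w\le r/2$. By the Weinstein–Aronszajn formula [13, Section IV.6], the spectrum of $K_G$ in $\{|\lambda|>r/2\}$ consists of the zeros of
$$\delta_\sigma(\lambda)=\det\Big[\delta_{pq}-\sum_{n\ge0}\lambda^{-n-1}\big(K_GQ^n\mathbb 1_{A_q}\big)(\xi_p)\Big]_{p,q},$$
and the order of a zero is its algebraic multiplicity as an eigenvalue.

The same estimates hold for $K_0$, and give a determinant $\delta_0$ with the same cells. Expanding $Q^n$ shows that each coefficient of the series is a polynomial in the numbers $K_G^l(\xi_{p'},A_{q'})$. These numbers converge by Step 1, and the coefficients are $O((r/2)^n)$ uniformly in $\sigma$. Hence $\delta_\sigma\to\delta_0$ locally uniformly.

By Hurwitz's theorem, the eigenvalues of $K_G$ converge to those of $K_0$, with multiplicities. Away from them, Cramer's rule bounds $\|(\lambda-K_G)^{-1}\|_w$ uniformly. In the supremum norm the resolvent is therefore bounded by $\sigma^{-C}$.

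**Step 4: the limit spectrum.** The operator $K_0^{n_O}$ is a direct sum of $n_O$ operators, each covered by Lemma A.1 with $\theta^{n_O}$ in place of $\theta$. Since $K_0$ permutes the copies of $\mathbb R^d$ cyclically, it is similar to $e^{2\pi\mathrm i/n_O}K_0$. Its eigenvalues in $\{|\lambda|>r/2\}$ are therefore the solutions of (3.1), with the stated multiplicities. ∎

## 9 Last steps of the proofs

### 9.1 Proof of Theorem 3.1

Choose small open neighbourhoods $G_O\subset\Sigma$ of the sets $O\cap\Sigma$, taking $G_O$ empty if $O$ misses $\Sigma$. On the rest of $\Sigma$ we have $\mathcal E\circ\varphi_{s_0}\le\mathcal E-3\eta$ for some $\eta>0$.

Decrease $\eta$ so that the slabs $\{|\mathcal E-\mathcal E(O)|\le\eta\}$ are disjoint, and so that the slab of $O$ meets no $G_{O'}$ with $O'\ne O$. Outside these slabs, $\mathcal E\circ\varphi_{s_0}\le\mathcal E-2\eta'$ for some $\eta'>0$. Cut this remaining part of $\Sigma$ into slabs of width at most $\eta'$.

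Order all slabs by decreasing $\mathcal E$. Split the slab of each $O$ into its part in $G_O$, followed by the rest. By Lemma 6.4, up to probability $e^{-c/\varepsilon}$, a step never leads to an earlier piece of this partition. Up to the same error, it stays in the same piece only if that piece is a neighbourhood $G$ of some $O\cap\Sigma$.

Thus $K=K^\triangle+O(e^{-c/\varepsilon})$, where $K^\triangle$ is block triangular with a fixed number of blocks. Each diagonal block is zero or one of the $K_G$. By Proposition 8.1 and back substitution, $K^\triangle$ has the required spectrum and resolvent bound.

A Neumann series transfers the resolvent bound to $K$. It also shows that the Riesz projections of $K$ and $K^\triangle$ around each resonance differ by $o(1)$, so that they have the same rank. Finally, (3.2) follows by integrating $\lambda^n(\lambda-K)^{-1}$ over $|\lambda|=\rho$. ∎

### 9.2 Proof of Theorem 3.2

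Partition $\Sigma$ into Borel sets $\Sigma_j$ with $\Sigma\cap\mathcal A_j\subset\Sigma_j\subset\overline{\mathcal A_j}$, and put $\Sigma_\partial=\{\partial\}$. Let $P_{ij}(n)=\mathbb P^{\varrho_i}\{X_n\in\Sigma_j\}$. Fix a small $\eta>0$, then a sufficiently small $\kappa>0$, and set $m=\lceil e^{\kappa/\varepsilon}\rceil$.

**Step 1: transition probabilities.** By Lemma 6.3 and (7.1), for $m\le n\le2m$,
$$P_{ij}(n)\le e^{-[H(i,j)-n_\star\kappa-o(1)]/\varepsilon}\qquad(j\ne i,\text{ including }j=\partial).\tag{9.1}$$
We claim that, if $i\to j$ is direct,
$$P_{ij}(n)=nT_ir_{ij}\,[1+O(\eta)].\tag{9.2}$$
Lemma 7.1 gives $nr_{ij}=e^{-[H(i,j)-\kappa+o(1)]/\varepsilon}$. There are three ways to have $X_n\in\Sigma_j$.

*(i) $\tau_i\le t_n$ and $Z_{\tau_i}\in U_j$.* By (2.2), (6.1) and $n\Lambda_i\to0$, this event has probability $nT_ir_{ij}[1+O(\eta)]$. Given the event, Lemma 6.2 shows that the process then stays in $\mathcal A_j\cap\mathcal D$ for a time $(n+1)\varepsilon^{-2}$, with probability $1-o(1)$. In that case $X_n\in\Sigma_j$, outside a negligible event.

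*(ii) $\tau_i\le t_n$ and $Z_{\tau_i}\in U_l$ with $l\ne i,j$.* By (7.1), Lemma 6.2 and (2.1), this case contributes at most $e^{-[H(i,j)+c-2n_\star\kappa]/\varepsilon}$, with $c$ independent of $\kappa$. This is $o(nr_{ij})$.

*(iii) $t_n<\tau_i$.* Apply Lemma 6.1(b) from step $n-\lceil\varepsilon^{-2}\rceil$. Outside a negligible event, the chain visits an arbitrarily small fixed neighbourhood of $x_i^\star$ during the remaining steps. From there it must reach $\overline{\mathcal A_j}$ within time $2\varepsilon^{-4}$. By Lemma 6.2, this case contributes at most $e^{-[H(i,j)-o(1)]/\varepsilon}=o(nr_{ij})$.

This proves (9.2).

**Step 2: reduction to a matrix.** For $1\le i,j\le N$, let
$$\tilde P_{ij}(n)=\mathbb E^{\varrho_i}\big[(K^n\mathsf P\mathbb 1_{\Sigma_j})(X_0)\big].$$
By (3.2), $\tilde P_{ij}(n)-P_{ij}(n)$ is negligible for $n\ge m$. So $\tilde P(n)=\mathrm{id}+O(e^{-c/\varepsilon})$ for $m\le n\le2m$, with $c$ independent of small $\kappa$.

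By definition $\tilde P(n)=\mathsf SK^n\mathsf T$, for linear maps $\mathsf T:\mathbb C^N\to\operatorname{ran}\mathsf P$ and $\mathsf S:\operatorname{ran}\mathsf P\to\mathbb C^N$. Since $\mathsf P$ has rank $N$ and $\tilde P(m)$ is invertible, both maps are invertible. Hence $\tilde P(m)^{-1}\tilde P(m+l)$ has eigenvalues $\lambda_0^l,\dots,\lambda_{N-1}^l$.

Taking $l=1$ gives $m|1-\lambda_k|\to0$. Taking $l=m$ shows that the numbers
$$z_k=\frac{1-\lambda_k^m}m=(1-\lambda_k)[1+o(1)]$$
are the eigenvalues of $\tilde P(m)^{-1}\mathsf A$, where $\mathsf A=[\tilde P(m)-\tilde P(2m)]/m$.

Row $i$ of $\mathsf A$ can be written as $\sum_{j\ne i}w_{ij}(e_i-e_j)$, where $j$ includes $\partial$ and $e_\partial=0$. Up to negligible terms, $w_{ij}=[P_{ij}(2m)-P_{ij}(m)]/m$. Thus $|w_{ij}|$ obeys the bound (9.1), and $w_{ij}=T_ir_{ij}[1+O(\eta)]$ for direct transitions.

**Step 3: forests.** In this step forests may contain arrows to $\partial$. The weight of a forest is the product of its $w_{ij}$.

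Expand a $k\times k$ minor of $\mathsf A$ multilinearly in its rows. A choice of arrows containing a cycle gives dependent rows. So the minor is a linear combination, with bounded coefficients, of weights of forests with $k$ arrows. By the matrix-forest theorem, the sum of the principal $k\times k$ minors is exactly the sum of all these weights.

For $k\le N-1$, a cheapest forest has no arrow to $\partial$. Indeed, such an arrow can be redirected to a vertex of $\{1,\dots,N\}$ with no outgoing arrow, and this lowers the cost by Assumption 2.3.

Nor does a cheapest forest contain an arrow $i\to j$ with $H(i,j)=H(i,l)+H(l,j)$ for some $l\neq i,j$. If the path from $l$ avoids $i$, replace that arrow by $i\to l$. Otherwise, replace that arrow and the one leaving $l$ by $i\to l$ and $l\to j$. Either change gives a cheaper forest.

For small $\kappa$, (9.1) and Lemma 7.1 show that forests outside $\mathfrak F_k$ have weight $o(c_k)$. Since $\tilde P(m)^{-1}=\mathrm{id}+o(1)$, the Cauchy–Binet formula shows that the $k$th elementary symmetric function of $z_0,\dots,z_{N-1}$ equals $c_k[1+O(\eta)]$, for $k\le N-1$.

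A forest with $N$ arrows contains an arrow to $\partial$, and so costs at least $E_{N-1}+H_\partial$. Consequently
$$\Big|\prod_{k=0}^{N-1}(z-z_k)-z\,\mathfrak p(z)\Big|\le C\eta\,|z|\sum_{k=0}^{N-1}c_k|z|^{N-1-k}+c_{N-1}\,e^{-(H_{\max}+2c)/\varepsilon}.\tag{9.3}$$

**Step 4: roots.** Adding arrows to a forest one at a time gives $E_{N-1}\le E_k+(N-1-k)H_{\max}$. Comparing the other terms of $\mathfrak p$ with its constant term, we get $|\nu_k|\ge e^{-[H_{\max}+o(1)]/\varepsilon}$.

Fix $\beta\in(0,\frac12)$. Outside the discs $|z-\nu_k|<\beta|\nu_k|$,
$$\sum_kc_k|z|^{N-1-k}\le\prod_k(|z|+|\nu_k|)\le(3/\beta)^{N-1}|\mathfrak p(z)|.$$
Add the disc $|z|<e^{-(H_{\max}+c)/\varepsilon}$, which is disjoint from the others. If $\eta$ is small in terms of $\beta$, the right-hand side of (9.3) is smaller than $|z\,\mathfrak p(z)|$ outside all the discs.

By Rouché's theorem, each component of their union contains as many $z_k$ as roots of $z\,\mathfrak p(z)$. The added disc contains exactly one $z_k$, and the corresponding eigenvalue is real by conjugation symmetry. It is $\lambda_0$, because the spectral radius of the positive operator $K$ belongs to its spectrum and is at most $1$. Since $\beta$ is arbitrary, the theorem follows. ∎

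### 9.3 Proof of Theorem 3.4

**Step 1: sub- and supersolutions.** Let $G$ be a union of small disjoint closed neighbourhoods of the gates in $\mathcal O$. We take it disjoint from $\partial\mathcal D$ and the $U_l$, and so small that Lemma 5.3 and (5.4)–(5.6) apply in it.

Let $\Phi$ be the standard normal distribution function. On $G$, set
$$\ell_\pm=\ell+\varepsilon\ell_1\pm A\varepsilon^2,\qquad q_\pm=\Phi(\ell_\pm/\sigma).$$
Since $\Phi''(s)=-s\Phi'(s)$,
$$\mathcal Lq_\pm=\frac{\Phi'(\ell_\pm/\sigma)}\sigma\Big[f\cdot\nabla\ell_\pm+\frac\varepsilon2\Delta_D\ell_\pm-\frac12\ell_\pm|\nabla\ell_\pm|_D^2\Big].$$
The terms of order $1$ and $\varepsilon$ in the bracket vanish, by (5.4) and (5.5). What remains is $\varepsilon^2\big[O(1)\mp\frac A2|\nabla\ell_\pm|_D^2\big]$, where the $O(1)$ does not depend on $A$. For a large fixed $A$, therefore,
$$\mathcal Lq_+\le0\le\mathcal Lq_-\qquad\text{on }G.\tag{9.4}$$

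**Step 2: test functions.** Let $\chi$ be a smooth cutoff with values in $[0,1]$, supported in the interior of $G$, and equal to $1$ on an open neighbourhood $G'$ of the gates. Put $F=\{V\le H\}\setminus G'$.

By (5.3), $F_1=F\cap\mathcal A_j$ equals $F\cap\{\bar V=0\}$. So $F_1$ and $F_0=F\setminus\mathcal A_j$ are disjoint compact sets, and $\bar V>0$ on $F_0$. Choose a smooth $\psi_0$ with values in $[0,1]$ such that
$$\psi_0=1\ \text{ near }F_1\cup U_j,\qquad\psi_0=0\ \text{ near }F_0\cup\partial\mathcal D\cup\bigcup_{l\ne j}U_l .$$
Define $\psi_\pm=\chi q_\pm+(1-\chi)\psi_0$ and $\mathcal J_\pm=\mathcal L\psi_\pm-\chi\mathcal Lq_\pm$.

On $\{V<H\}$ we have $\psi_\pm=\chi q_\pm\le Ce^{-\bar V/\varepsilon}$, by Lemma 5.3. Lemma 7.1 therefore gives $\Lambda_i\int\psi_\pm\varrho_i\le e^{-(H+c)/\varepsilon}$. By (4.1) and (9.4),
$$\int\mathcal J_-\,\varrho_i\ \le\ r_{ij}\ \le\ \int\mathcal J_+\,\varrho_i+e^{-(H+c)/\varepsilon}.\tag{9.5}$$

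**Step 3: localisation.** The functions $\mathcal J_\pm$ are bounded and vanish on $G'$. On a neighbourhood of $F$, the function $\psi_0$ is locally constant, and
$$\mathcal J_\pm=(q_\pm-\psi_0)\,\mathcal L\chi+\varepsilon\,\nabla\chi\cdot D\nabla q_\pm .$$
Outside $G'$ and this neighbourhood, $V\ge H+c$. Near $F_1\cap\operatorname{supp}\nabla\chi$ we have $V\ge H$ and $\ell\ge c$, so that $\mathcal J_\pm=O(e^{-c/\varepsilon})$. By (7.2), these two regions contribute $O(e^{-(H+c)/\varepsilon})$ to (9.5).

Near $F_0\cap\operatorname{supp}\nabla\chi$ we have $\ell\le-c$. The Gaussian tail expansion and (5.6) give
$$q_\pm=\frac\sigma{\sqrt{2\pi}}\,\bar a\,e^{-\bar V/\varepsilon}[1+O(\varepsilon)],\qquad\varepsilon\nabla q_\pm=q_\pm\,[-\nabla\bar V+O(\varepsilon)].$$
Hence, in this region,
$$\mathcal J_\pm=\frac\sigma{\sqrt{2\pi}}\,\bar a\,e^{-\bar V/\varepsilon}\,\big[\bar b\cdot\nabla\chi+O(\varepsilon)\big].\tag{9.6}$$
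By (7.2), we may also discard the part of this region where $V+\bar V\ge H+c$. What is left is an arbitrarily small neighbourhood of $\mathcal I\cap\operatorname{supp}\nabla\chi$. This set equals $\mathcal O\cap F_0\cap\operatorname{supp}\nabla\chi$, so it is a compact subset of $\Omega\cap\bar\Omega$. Proposition 7.2 applies near it.

**Step 4: reduction to the cut.** On $\Omega\cap\bar\Omega$, consider the vector field $\hat b=\frac12(b+\bar b)$, with flow $\hat\phi_t$. By (5.2),
$$\hat b\cdot\nabla(V+\bar V)=\mathcal H(z,\nabla V)-\mathcal H(z,-\nabla\bar V)=0.\tag{9.7}$$
On $\mathcal I$ we have $\nabla(V+\bar V)=0$ and $\hat b=b=\bar b$. Since $\hat b=b-\frac12D\nabla(V+\bar V)$, the transport equations (3.3) and (5.6) give, on $\mathcal I$,
$$\operatorname{div}(a\bar a\hat b)=\bar a\operatorname{div}(ab)+a\,\bar b\cdot\nabla\bar a-\tfrac12a\bar a\,\Delta_D(V+\bar V)=0.\tag{9.8}$$

Choose $T$ such that the arcs $\{\hat\phi_t(y):|t|<T\}$, $y\in\mathcal I_h$, cover $\mathcal I\cap\operatorname{supp}\nabla\chi$. Along each of them, $\chi$ goes from $0$ to $1$.

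The integral in (3.5) is at least $c\,\sigma^de^{-H/\varepsilon}$. Errors of order $e^{-(H+c)/\varepsilon}$ are therefore irrelevant, and in particular we may shrink $\mathcal C$. Then $V$ increases strictly along the arcs through $\mathcal C$. So $(y,t)\mapsto\hat\phi_t(y)$ embeds $\mathcal C\times[-T,T]$ onto a neighbourhood of $\mathcal I\cap\operatorname{supp}\nabla\chi$. Its Jacobian $J$ satisfies $J(y,0)=|\hat b\cdot\mathbf n|$ and $\partial_tJ=J\operatorname{div}\hat b$.

By Proposition 7.2, (9.6) and (9.7),
$$\int\mathcal J_\pm\,\varrho_i=\frac{\sigma\,(2\pi\varepsilon)^{-d_i/2}}{\sqrt{2\pi}}\int_{\mathcal C}\big[\Theta(y)+o(1)\big]\,e^{-(V+\bar V)(y)/\varepsilon}\,dA(y),$$
where the $o(1)$ is uniform and
$$\Theta(y)=\int_{-T}^T\big(a\bar a\;\bar b\cdot\nabla\chi\big)(\hat\phi_t(y))\,J(y,t)\,dt .$$
For $y\in\mathcal I_h$, (9.8) shows that $a\bar aJ$ does not depend on $t$. Thus $\Theta(y)=a\bar a\,|b\cdot\mathbf n|(y)>0$.

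The function $\Theta$ is continuous, and the normalised measure $e^{-(V+\bar V)/\varepsilon}dA$ concentrates on $\mathcal I_h$. We may therefore replace $\Theta$ by $a\bar a|b\cdot\mathbf n|$. The two bounds in (9.5) then agree, which proves (3.5).

In the non-degenerate case, the kernel of $\nabla^2(V+\bar V)$ at a point of $\mathcal I_h$ is spanned by $b$, which is transversal to $\mathcal C$. The Hessian of the restriction of $V+\bar V$ to $\mathcal C$ thus has determinant
$$\frac{|b\cdot\mathbf n|^2}{|b|^2}\,\det\nolimits_\perp\nabla^2(V+\bar V)>0 .$$
So $\mathcal I_h$ is finite, and Laplace's method gives (3.6). ∎

### 9.4 Proofs of Corollary 3.5 and Remark 3.6

By (3.6), $c_l\sim\hat c_l\,\sigma^le^{-E_l/\varepsilon}$. Substitute $z=\alpha\sigma e^{-\Delta/\varepsilon}$ in $\mathfrak p$. After normalisation, $\mathfrak p$ converges to the polynomial in $\alpha$ given in the corollary. As $\Delta$ runs over the slopes, these polynomials have $N-1$ nonzero roots in total. Hurwitz's theorem and Theorem 3.2 give the asymptotics.

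If the increments of $E_l$ are strictly increasing, the $|1-\lambda_k|$ lie on different exponential scales. The $\lambda_k$ are then simple, and they are real because the spectrum is symmetric under conjugation.

For Remark 3.6, enlarge $\mathcal D$ slightly while keeping the same sections. The assumptions persist. By (S1) and Lemma 6.1, the kernel without killing differs by $O(e^{-c/\varepsilon})$ in norm from the kernel killed on the new boundary. The Neumann series argument of Section 9.1 therefore gives Theorem 3.1 for it.

In Section 9.2, removing the killing changes each $P_{ij}(n)$ by at most $P_{i\partial}(n)$. For small $\kappa$, (9.1) and Assumption 2.3 show that this is $O(e^{-(H_{\max}+c)/\varepsilon})$. Thus (9.1) and (9.2) remain valid, and the rest of the proof is unchanged. ∎

## Appendix A. Linear Gaussian chains

Let $M=\operatorname{diag}(M_s,M_u)$, with $\|M_s\|,\|M_u^{-1}\|\le\theta<1$ and eigenvalues $\mu_1,\dots,\mu_d$. Let $K_0\phi(\xi)=\mathbb E\,\phi(M\xi+\Xi)$, where $\Xi$ is a centred Gaussian vector with covariance $\mathsf C>0$. Let $w$ be the weight (8.2), with $\alpha>k+d$ for an integer $k\ge1$.

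**Lemma A.1.** *Let $|\lambda|>\theta^k$. In the space $\{\|\phi\|_w<\infty\}$, the generalised eigenspace of $K_0$ for $\lambda$ has dimension equal to the number of times $\lambda$ occurs in (3.1) with $n_O=1$.*

*Proof.* Set
$$\mathsf B_u=\sum_{l\ge1}M_u^{-l}\mathsf C_{uu}(M_u^{-l})^{\mathsf T},\qquad\mathsf g(\xi)=\exp\big(-\tfrac12\xi^u\cdot\mathsf B_u^{-1}\xi^u\big).$$
Then $\mathsf B_u+\mathsf C_{uu}=M_u\mathsf B_uM_u^{\mathsf T}$. Completing the square gives, for every polynomial $P$,
$$K_0(P\mathsf g)(\xi)=|\det M_u|^{-1}\,\mathsf g(\xi)\;\mathbb E\,P(\tilde M\xi+\tilde\Xi).$$
Here $\tilde\Xi$ is a centred Gaussian vector. The matrix $\tilde M$ is block triangular, with diagonal blocks $M_s$ and $\mathsf B_u(M_u^{\mathsf T})^{-1}\mathsf B_u^{-1}$.

So $K_0$ does not raise the degree of $P$. On the terms of top degree, it acts as $|\det M_u|^{-1}$ times composition with $\tilde M$. Its eigenvalues on the functions $P\mathsf g$ are therefore exactly those in (3.1), with multiplicities. Those of modulus greater than $\theta^k$ have generalised eigenfunctions with $\deg P<k$, and these have finite $w$-norm.

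It remains to show that there are no other generalised eigenfunctions. The density of $K_0^n(\xi,dy)$ is
$$|\det M_u|^{-n}\;\mathsf n_{\mathsf B_n}\big(y^s-M_s^n\xi^s,\ M_u^{-n}y^u-\xi^u\big).$$
Here $\mathsf n_{\mathsf B}$ is the centred Gaussian density with covariance $\mathsf B$. The matrix $\mathsf B_n$ is the covariance of $\sum_{l=0}^{n-1}(M_s^l\Xi_l^s,\,M_u^{l-n}\Xi_l^u)$, where the $\Xi_l$ are independent copies of $\Xi$. One has $\mathsf B_n=\mathsf B_\infty+O(n\theta^n)$, where $\mathsf B_\infty>0$ is block diagonal with unstable block $\mathsf B_u$.

Expand $\mathsf n_{\mathsf B_n}(\dots)$ by Taylor's formula, to order $k-1$, in the small matrices $M_s^n$, $M_u^{-n}$ and $\mathsf B_n-\mathsf B_\infty$. Each term is the product of $\mathsf g(\xi)$, a Gaussian in $y^s$, and a polynomial of degree at most $2k$ in $\xi$ and less than $k$ in $y^u$. Locally uniformly in $\xi$, the remainder is at most
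$$C(n\theta^n)^k(1+|y^u|)^ke^{-c|y^s|^2}.$$
Since $\alpha>k+d$, all these terms are integrable against $w(y)$. Hence, locally uniformly,
$$K_0^n\phi=P_n\,\mathsf g+O\big((n\theta^n)^k\|\phi\|_w\big),\qquad\deg P_n\le2k.\tag{A.1}$$

Now let $\phi$ be a generalised eigenfunction for $\lambda$. In the finite-dimensional invariant space that it generates, write $\phi=K_0^n\phi_n$, with $\|\phi_n\|_w\le Cn^C|\lambda|^{-n}$. Apply (A.1) to $\phi_n$. Since $|\lambda|>\theta^k$, the function $\phi$ is a locally uniform limit of functions $P\mathsf g$ with $\deg P\le2k$. These functions form a finite-dimensional space, so $\phi$ is one of them. ∎
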